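\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\capp}{\operatorname{Cap}}
\newenvironment{proof}{\par\noindent\emph{Proof.} }{\hfill$\square$\par\medskip}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Testing conditions for the analytic Carleson embedding on the bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

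\begin{abstract}
We characterize the Carleson measures for the analytic Hardy space $H^p$ of the bidisc for every $2<p<\infty$. It suffices to test the Szeg\H{o} integral on finite unions of Carleson boxes. An equivalent condition is capacitary. For $p=2$ the same conditions characterize the weak type embedding. We show that this is strictly weaker than the embedding itself, and deduce that no upper bound on the masses of sets can characterize the Carleson measures for $H^2$.
\end{abstract}

\section{Context of the problem}

In the disc, a measure gives an embedding of $H^p$ exactly when it satisfies a packing condition on boxes \cite{C1}. Analytic and harmonic functions lead to the same measures, and analyticity is visible only in the constants \cite{PTW}. Fladung and Petermichl \cite{FP} studied this gain in a model of martingales with Cauchy Riemann increments, where the sharp constant drops from $4$ to $e$.

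In the bidisc the question is more basic, since the class of measures itself has not been identified. Carleson \cite{C2} showed that the condition on single boxes is not sufficient. Chang \cite{Ch} found the right condition for separately harmonic functions. Her theorem is sometimes quoted for analytic functions, but for those it only gives sufficiency. The description of the Carleson measures for $H^p(\D^2)$ is recorded as an open problem in \cite{MPVZ} and \cite{CD}. An approach through Hankel operators relied on an argument that was later found to have a gap, see \cite{MPVZ}, \cite{HTV}.

We solve this problem for $p>2$ and show that a solution of the same kind is impossible for $p=2$. Both proofs use martingales with analytic increments, in the spirit of \cite{FP}. What makes them useful here is that they remain analytic when they are stopped.

\paragraph{The packing condition.}
Lebesgue measure $|\cdot|$ on $\T$ and $\T^2$ is normalized, and functions on $\T$ or $\T^2$ are identified with their Poisson extensions. Measures on $\D^2$ are finite, positive and Borel. For an arc $I$ with center $\zeta_I$ put
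\[ S(I)=\{r\zeta:\ \zeta\in I,\ 1-|I|\leqslant r<1\},\qquad z_I=(1-|I|)\zeta_I .\]
A rectangle $R=I\times J$ has the box $S(R)=S(I)\times S(J)$ and the point $z_R=(z_I,z_J)$.

\begin{theorem}[Chang]\label{chang}
Let $1<p<\infty$. The Poisson extension is bounded from $L^p(\T^2)$ to $L^p(\mu)$ if and only if
$\mu\big(\bigcup_{R\subset O}S(R)\big)\leqslant C|O|$ for all open $O\subset\T^2$.
\end{theorem}

From now on all arcs and rectangles are dyadic.

\paragraph{Formulations using testing and capacity.}
For a Borel set $E\subset\D^2$ consider the Szeg\H{o} integral
\[ K_E(w)=\int_E\frac{\dd\mu(z)}{(1-w_1\bar z_1)(1-w_2\bar z_2)},\qquad w\in\D^2 .\]
For a finite family $\mathcal R$ of rectangles let
\[ \capp_p(\mathcal R)=\inf\{\|f\|_p^p:\ f\in H^p(\D^2),\ |f(z_R)|\geqslant1\ \ \forall R\in\mathcal R\}. \]
If separately harmonic competitors were allowed, this would be comparable to the area of the union of the rectangles. Finally, let
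$f^*(z)=\max\{|f(z_R)|:z\in S(R)\}$. Our main result is the following.

\begin{theorem}\label{main}
Let $2<p<\infty$ and $p'=p/(p-1)$. For a measure $\mu$ on $\D^2$ the following are equivalent, and the best constants are comparable up to factors depending only on $p$.
\begin{itemize}
\item[(a)] $\int|f|^p\dd\mu\leqslant C\|f\|_p^p$ for all $f\in H^p(\D^2)$.
\item[(b)] $\|K_E\|_{H^{p'}}^p\leqslant C\mu(E)^{p-1}$ for every finite union $E$ of boxes.
\item[(c)] $\mu\big(\bigcup_{R\in\mathcal R}S(R)\big)\leqslant C\capp_p(\mathcal R)$ for every finite family $\mathcal R$.
\item[(d)] $\int(f^*)^p\dd\mu\leqslant C\|f\|_p^p$ for all $f\in H^p(\D^2)$.
\end{itemize}
\end{theorem}

Condition (b) has the form of Sawyer's testing condition \cite{Sa}. Condition (c) has the form of Stegenga's condition for the Dirichlet space \cite{St}, which was extended to the bidisc in \cite{AMPS}. Those theorems concern kernels that are positive or comparable to their real parts. The Szeg\H{o} kernel of the bidisc is not of this kind.

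\paragraph{The exponent $2$.}
The range in Theorem \ref{main} cannot be closed at its lower end.

\begin{theorem}\label{endpoint}
For $p=2$, each of the conditions (b) and (c) is equivalent to
\begin{equation}\label{weak}
\mu\{|f|>t\}\leqslant Ct^{-2}\|f\|_2^2\qquad\forall f\in H^2(\D^2),\ t>0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{example}
There is a measure $\mu$ that satisfies \eqref{weak}, and hence satisfies (b) with $p=2$ for all Borel sets $E$, although $H^2(\D^2)$ does not embed in $L^2(\mu)$.
\end{theorem}

No other choice of capacity, and no other choice of sets, can repair this.

\begin{theorem}\label{nosets}
Let $\mathcal E$ be any family of Borel subsets of $\D^2$ and let $c:\mathcal E\to[0,\infty]$ be any function. Then the condition
\[ \exists C:\quad \mu(E)\leqslant C\,c(E)\quad\forall E\in\mathcal E \]
does not characterize the Carleson measures for $H^2(\D^2)$.
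\end{theorem}

The closest earlier example we know is in \cite{MPV}, where testing on all sets fails for a positive Hardy operator on the bi-tree with a specially constructed weight. In our problem there is no weight to choose.

\subsection{A few words on the proofs}

\paragraph{Theorems \ref{main} and \ref{endpoint}.}
Following Maz'ya's truncation method \cite{Ma}, we would like to cut $\re f$ between the levels $2^k$ and $2^{k+1}$ without losing analyticity. We run $f$ along a pair of Brownian motions, as in \cite{GS}, stop the resulting martingale, and project back to the torus, as in \cite{V}. The difficulty is that a two-parameter martingale keeps moving after it has been stopped. We show that this motion consists of increments of two one-parameter martingales. Counting their crossings, in the manner of \cite{Br}, bounds it by means of the condition on single boxes alone.

\paragraph{Theorems \ref{example} and \ref{nosets}.}
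We start from a version of Carleson's counterexample, written as critical percolation on a tree. Its signs are placed at frequencies that analytic functions do not see. On clusters of many different sizes we then give a small drift to a second family of variables, which analytic functions do see. One function collects this drift at all sizes at once, but each size contributes at a different level $t$. The passage from independent variables to the circle uses rapidly increasing frequencies, as in \cite{B}.

\section{Notation and formalism}\label{notation}

Let $\mathcal D_i$ be the dyadic arcs of length $2^{-i}$, $i\geqslant0$. The sets $T(I)=\{z\in S(I):|z|<1-|I|/2\}$ partition $\D$. We put $T(I\times J)=T(I)\times T(J)$ and $\mu_R=\mu(T(R))$. In this section and the next, $2\leqslant p<\infty$ and $\mu$ satisfies the box condition
\begin{equation}\label{box}
\mu(S(R))\leqslant|R|\qquad\forall R .
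\end{equation}
Constants implied by $\lesssim$ depend only on $p$.

We use Carleson's theorem in the following form. If $\sigma(S(J))\leqslant A|J|$ for all $J$, then
\begin{equation}\label{carleson}
\int_\D\max_{J:\,z\in S(J)}|g(z_J)|^p\dd\sigma(z)\lesssim A\|g\|_p^p,\qquad g\in L^p(\T).
\end{equation}
Indeed, each level set of the integrand is a disjoint union of maximal boxes, and $|g(z_J)|$ is dominated on $J$ by the Hardy--Littlewood maximal function of $g$.

\paragraph{Oscillations.}
Let $D_\varrho(I)$ be the hyperbolic disc of radius $\varrho$ about $z_I$, and let $D_\varrho(I\times J)=D_\varrho(I)\times D_\varrho(J)$. Put
\[ \osc_\varrho(f,R)=\sup_{z\in D_\varrho(R)}|f(z)-f(z_R)|,\qquad O_\varrho f(z)=\max_{R:\,z\in S(R)}\osc_\varrho(f,R). \]
Fix $\varrho_0$ so that $T(I)\subset D_{\varrho_0}(I)$ for all $I$. Then $|f|\leqslant f^*+O_{\varrho_0}f$.

\begin{lemma}\label{osc}
For $f\in L^p(\T^2)$ we have $\|O_\varrho f\|_{L^p(\mu)}\leqslant C_{p,\varrho}\|f\|_p$.
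\end{lemma}

\begin{proof}
In one variable,
\begin{equation}\label{LP}
\sum_I|I|\sup_{D_\varrho(I)}|g-g(z_I)|^p\leqslant C_{p,\varrho}\|g\|_p^p .
\end{equation}
For $p=2$ this follows from the subharmonicity of $|\nabla g|^2$ and the Littlewood--Paley identity. The $L^\infty$ version is trivial, and we interpolate.

Let $g_I(\zeta)=\sup_{z_1\in D_\varrho(I)}|f(z_1,\zeta)-f(z_I,\zeta)|$ for $\zeta\in\T$. By Harnack's inequality, on $D_\varrho(I\times J)$ we have $|f(z_1,z_2)-f(z_I,z_2)|\leqslant C_\varrho\,g_I(z_J)$. The second marginal of $\mu$ restricted to $S(I)\times\D$ satisfies \eqref{carleson} with $A=|I|$. Replacing the maximum over $I$ by a sum, we get
\[ \int\max_{I,J:\,z\in S(I\times J)}g_I(z_J)^p\dd\mu(z)\lesssim\sum_I|I|\,\|g_I\|_p^p\leqslant C_{p,\varrho}\|f\|_p^p . \]
The oscillation in the second variable is treated symmetrically.
\end{proof}

\paragraph{The random walk.}
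Let $r_i=1-2^{-i}$. Let $Z_i$ be the point at which a planar Brownian motion started at $0$ first reaches the circle of radius $r_i$, and let $Z_\infty\in\T$ be its exit point. Thus $Z_0=0$. For $i\geqslant1$ the variable $\zeta_i=Z_i/r_i$ is uniform on $\T$. For $1\leqslant i<l\leqslant\infty$ the quotient $\zeta_l/\zeta_i$ is independent of $Z_0,\dots,Z_i$, and by rotation invariance it is also independent of $\zeta_l$. Its density is the Poisson kernel of radius $r_i/r_l$. Since $2^{-i-1}\leqslant1-r_i/r_l\leqslant2^{-i}$, this density is at most
\begin{equation}\label{poisson}
C\,2^i(1+2^i|\zeta-1|)^{-2}.
\end{equation}

Let $(W_j)$ be an independent copy of $(Z_i)$, and let $\cF_{ij}$ be generated by $Z_0,\dots,Z_i,W_0,\dots,W_j$. Let $R_{ij}=I_i\times J_j$ be the rectangle for which $(Z_i,W_j)\in T(R_{ij})$. For $R\in\mathcal D_i\times\mathcal D_j$ the event $\{R_{ij}=R\}$ has probability $|R|$, and we write $\Pb_R$ and $\E_R$ for conditioning on it. We lift $\mu$ to a measure $\nu$ on the triples $(i,j,\omega)$ by
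\[ \int\Phi\dd\nu=\E\sum_{i,j\geqslant0}\frac{\mu_{R_{ij}}}{|R_{ij}|}\,\Phi_{ij}=\sum_{i,j}\ \sum_{R\in\mathcal D_i\times\mathcal D_j}\mu_R\,\E_R\Phi_{ij}. \]

\begin{lemma}\label{walk}
(i) If $w_{st}\geqslant0$ is $\cF_{st}$ measurable, then
\begin{equation}\label{packing}
\int\sum_{s\leqslant i,\ t\leqslant j}w_{st}\dd\nu\lesssim\E\sum_{s,t}w_{st}.
\end{equation}
(ii) For every $\eta>0$ there is $\varrho$ such that $\Pb_R\{(Z_s,W_t)\notin D_\varrho(R')\}\leqslant\eta$ whenever $R\subset R'\in\mathcal D_s\times\mathcal D_t$.
\end{lemma}

\begin{proof}
By \eqref{poisson} there are numbers $\gamma_I\geqslant0$, $I\in\mathcal D_s$, depending on $Z_s$, with $\sum\gamma_I\lesssim1$ and
\[ \Pb(I_i=I'\,|\,\cF_{st})\leqslant\gamma_I|I'|/|I|\qquad\text{for } I'\in\mathcal D_i,\ I'\subset I .\]
The cases $s=0$ and $i=s$ are immediate. With corresponding numbers $\gamma'_J$ for the second walk,
\[ \E\Big(\sum_{i\geqslant s,\,j\geqslant t}\frac{\mu_{R_{ij}}}{|R_{ij}|}\,\Big|\,\cF_{st}\Big)\leqslant\sum_{I\in\mathcal D_s,\,J\in\mathcal D_t}\gamma_I\gamma'_J\frac{\mu(S(I\times J))}{|I\times J|}\lesssim1 .\]
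This gives (i). For (ii), note that conditionally on $\zeta_i$ we have $|\zeta_s-\zeta_i|\leqslant A2^{-s}$ outside an event of probability $O(1/A)$, again by \eqref{poisson}. For $s=0$ we simply have $Z_0=z_\T$. The same holds for the second walk.
\end{proof}

\paragraph{Back to functions.}
For an integrable function $G$ of the two walks, define $\pi G$ on $\T^2$ by $\pi G(Z_\infty,W_\infty)=\E(G|Z_\infty,W_\infty)$.

\begin{lemma}\label{projection}
$\displaystyle\sum_R\int_{T(R)}|\pi G(z)-\E_RG|^p\dd\mu(z)\lesssim\|G\|_p^p$.
\end{lemma}

\begin{proof}
By Lemma \ref{osc} we may replace $\pi G(z)$ by $\pi G(z_R)$. First let $G$ depend on one walk only. Put $\E_IG=\E(G|I_i=I)$ for $I\in\mathcal D_i$, and $\E'_IG=\pi G(z_I)$. We claim that
\begin{equation}\label{onevar}
\sum_I|I|\,|\E_IG-\E'_IG|^p\lesssim\|G\|_p^p .
\end{equation}
By interpolation with $L^\infty$ it suffices to take $p=2$. With $G'=G-\pi G(Z_\infty)$ we have
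\[ \E_IG-\E'_IG=\E_IG'+\E_I\big(\pi G(Z_i)-\pi G(z_I)\big). \]
The second term is covered by \eqref{LP}. Put $v_{i,n}=\zeta_i^n-r_i^{|n|}Z_\infty^n$. As $G'$ is orthogonal to all functions of $Z_\infty$,
\[ \sum_I|I|\,|\E_IG'|^2\leqslant\sum_{i\geqslant1}\|\E(G'|Z_i)\|_2^2=\sum_{i\geqslant1}\sum_{n\in\mathbb Z}|\langle G',v_{i,n}\rangle|^2 . \]
The $v_{i,n}$ have norm at most $1$, and by rotation invariance they are orthogonal for different $n$. For $i<l$,
\[ 0\leqslant\langle v_{i,n},v_{l,n}\rangle=(r_i/r_l)^{|n|}(1-r_l^{2|n|})\leqslant e^{-|n|2^{-i-1}}\,2|n|2^{-l}\leqslant2\cdot2^{i-l}. \]
By Schur's test their Gram matrix is bounded, and \eqref{onevar} follows.

For fixed $I$ we have $\sum_{J'\subset J}\mu_{I\times J'}\leqslant|I||J|$. So \eqref{carleson} and \eqref{onevar} give, for $G$ depending on the second walk,
\[ \sum_J\mu_{I\times J}\big(|\E_JG|^p+|\E'_JG|^p\big)\lesssim|I|\,\|G\|_p^p, \]
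and similarly with the variables exchanged. Now write
\[ \E_I\otimes\E_J-\E'_I\otimes\E'_J=(\E_I-\E'_I)\otimes\E_J+\E'_I\otimes(\E_J-\E'_J). \]
To each term apply the last estimate in one variable and then \eqref{onevar} in the other.
\end{proof}

We write $G_{ij}=\E(G|\cF_{ij})$, and $\Delta_{ij}G=G_{ij}-G_{i-1,j}-G_{i,j-1}+G_{i-1,j-1}$ for $i,j\geqslant1$. When $G$ is regarded as a function on the space of $\nu$, we mean the process $(G_{ij})$. Burkholder's inequality in two parameters \cite{Me} states that for $1<q<\infty$
\begin{equation}\label{burkholder}
c_q\Big\|\sum_{i,j\geqslant1}\Delta_{ij}G\Big\|_q\leqslant\Big\|\Big(\sum_{i,j\geqslant1}|\Delta_{ij}G|^2\Big)^{1/2}\Big\|_q\leqslant C_q\|G\|_q .
\end{equation}

\section{The stopping problem}

We begin with a one-parameter fact. Its important feature is that $w_{ab}$ does not depend on what happens before time $a$.

\begin{lemma}\label{crossing}
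Let $h>0$ and let $m_0=0,m_1,\dots,m_n$ be a real martingale. There are $w_{ab}\geqslant0$, $0\leqslant a<b\leqslant n$, each a fixed Borel function of the increments $m_l-m_{l-1}$, $a<l\leqslant b$, such that
\[ (|m_b-m_a|-h)_+\leqslant\sum_{a\leqslant a'<b'\leqslant b}w_{a'b'},\qquad\E\sum_{a<b}w_{ab}\leqslant\frac4h\,\E\Big(|m_n|-\frac h4\Big)_+^2 . \]
\end{lemma}

\begin{proof}
Call $(a,b)$ a crossing at $x\in\mathbb R$ if one of $m_a,m_b$ is at most $x-h/2$, the other is at least $x+h/2$, and $|m_l-x|<h/2$ for $a<l<b$. Let $w_{ab}$ be the Lebesgue measure of the set of such $x$. By translation invariance it depends only on the increments. If $[x-h/2,x+h/2]$ lies between $m_a$ and $m_b$, then there is a crossing at $x$ within $[a,b]$. This gives the first inequality.

Let $x\geqslant0$. Distinct crossings at $x$ contain distinct upcrossings or downcrossings of $[x+h/4,x+h/2]$. Since $m_0=0$, there are no more downcrossings than upcrossings. By Doob's upcrossing inequality, the expected number of crossings at $x$ is therefore at most $\frac8h\E(m_n-x-h/4)_+$. Integrate over $x\geqslant0$, and argue with $-m$ for $x<0$.
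\end{proof}

Now let $U$ be real, bounded and $\cF_{nn}$ measurable, with $U_{i0}=U_{0j}=0$. Put $U^*_{ij}=\max_{s\leqslant i,\,t\leqslant j}U_{st}$. For $k\in\mathbb Z$ define
\[ \Gamma_k=\{(i,j,\omega):U^*_{ij}>2^k\},\qquad \Theta_kG=\sum_{1\leqslant i,j\leqslant n}\one_{\{U^*_{i-1,j-1}\leqslant2^k\}}\Delta_{ij}G . \]
The multipliers are $\cF_{i-1,j-1}$ measurable. So by \eqref{burkholder} the operators $\Theta_k$ are uniformly bounded on each $L^q$, $1<q<\infty$. Outside $\Gamma_k$ we have $(\Theta_kU)_{ij}=U_{ij}$. On $\Gamma_k$ we want $(\Theta_kU)_{ij}$ to stay near $2^k$, and we measure the failure by
\[ e_k=|(\Theta_kU)_{ij}-2^k|\,\one_{\Gamma_k},\qquad\varepsilon_k=\int(e_k-2^{k-4})_+\dd\nu . \]

\begin{lemma}\label{stopping}
We have $\sup_k2^k\varepsilon_k\lesssim\|U\|_2^2$. For $p>2$ we have $\sum_k2^{k(p-1)}\varepsilon_k\lesssim\|U\|_p^p$.
\end{lemma}

\begin{proof}
Fix $k$ and put $Y=\Theta_kU$ and $h=2^{k-6}$. At a point of $\Gamma_k$, choose a minimal pair $(s,t)\leqslant(i,j)$ with $U_{st}>2^k$. Then $s,t\geqslant1$. The multiplier in $\Theta_k$ at $(l,l')$ equals $1$ when $l\leqslant s$ and $l'\leqslant t$, and it equals $0$ when $l>s$ and $l'>t$. Therefore
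\begin{equation}\label{corner}
Y_{ij}=U_{st}+(Y_{in}-Y_{sn})+(Y_{nj}-Y_{nt}).
\end{equation}
By minimality $U_{s-1,t}\leqslant2^k$, so that
\[ 0<U_{st}-2^k\leqslant\mathcal J_{ij}:=\max_{1\leqslant l\leqslant i,\ l'\leqslant j}|U_{ll'}-U_{l-1,l'}| . \]

\emph{The jump.} Let $w_{st}$ be the increment in $t$ of $\max_{l'\leqslant t}|U_{sl'}-U_{s-1,l'}|^p$. Then $\mathcal J_{ij}^p\leqslant\sum_{s\leqslant i,\,t\leqslant j}w_{st}$. By \eqref{packing}, Doob's maximal inequality and $p\geqslant2$,
\begin{equation}\label{jump}
\int\mathcal J^p\dd\nu\lesssim\sum_s\|U_{sn}-U_{s-1,n}\|_p^p\lesssim\|U\|_p^p .
\end{equation}

\emph{The two increments.} Apply Lemma \ref{crossing} to $m_l=Y_{ln}$, and now let $w_{ab}$ denote the weights it provides. Put $\tau_a=\inf\{t:U^*_{at}>2^k\}$, which is non-increasing in $a$. The event $\{\tau_a=t\}$ belongs to $\cF_{at}$. On it the multiplier vanishes for $l>a$, $l'>t$, so that
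\[ m_l-m_{l-1}=Y_{lt}-Y_{l-1,t}\qquad\text{for all }l>a .\]
Hence $w_{ab}\one_{\{\tau_a=t\}}$ is $\cF_{bt}$ measurable. For the index $s$ in \eqref{corner} we have $\tau_a\leqslant j$ whenever $a\geqslant s$. Thus
\[ (|Y_{in}-Y_{sn}|-h)_+\leqslant\sum_{b\leqslant i,\ t\leqslant j}\ \sum_{a<b}w_{ab}\one_{\{\tau_a=t\}} . \]
By \eqref{packing}, the $\nu$ integral of the right side is $\lesssim\E\sum_{a<b}w_{ab}$. The last term in \eqref{corner} is treated symmetrically. Since $3h\leqslant2^{k-4}$, we obtain
\begin{equation}\label{epsk}
\varepsilon_k\lesssim\int(\mathcal J-2^{k-6})_+\dd\nu+2^{-k}\,\E(|\Theta_kU|-2^{k-8})_+^2 .
\end{equation}

Together with \eqref{jump} for $p=2$, this gives the first claim. Now let $p>2$. The first term in \eqref{epsk}, multiplied by $2^{k(p-1)}$ and summed, is $\lesssim\int\mathcal J^p\dd\nu$. For the second term, split $U$ according to whether $|U|>2^k$, and use the bounds for the linear operator $\Theta_k$ on $L^2$ and $L^{2p}$. This gives
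\[ 2^{k(p-2)}\E(|\Theta_kU|-2^{k-8})_+^2\lesssim2^{k(p-2)}\E|U|^2\one_{\{|U|>2^k\}}+2^{-kp}\E|U|^{2p}\one_{\{|U|\leqslant2^k\}} . \]
Because $p>2$, the sum over $k$ is $\lesssim\E|U|^p$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{endpoint}}

Let $2\leqslant p<\infty$.

\subsection{The direct implications}

For polynomials $g$, the integral $\int_Eg\dd\mu$ is the pairing of $g$ with $K_E$. So (b) implies
\begin{equation}\label{dual}
\Big|\int_Eg\dd\mu\Big|\leqslant C^{1/p}\|g\|_p\,\mu(E)^{1/p'},\qquad g\in H^\infty(\D^2).
\end{equation}
Conversely, \eqref{dual} implies (b) with a comparable constant, because the Szeg\H{o} projection is bounded on $L^{p'}(\T^2)$. The weak type $(p,p)$ embedding gives \eqref{dual} for every Borel set $E$. In particular, (a) implies (b).

For $R=I\times J$ let $g_R=g_I\otimes g_J$, where
\[ g_I(z)=\Big(1+\frac{1-\bar\zeta_Iz}{100|I|}\Big)^{-1}. \]
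Then $|g_R-1|\leqslant1/10$ on $S(R)$ and $\|g_R\|_p^p\lesssim|R|$. Testing on multiples of $g_R$ shows that each of the conditions (a)--(d) implies $\mu(S(R))\lesssim C|R|$. So Lemma \ref{osc} is available under each of them.

Condition (c) is a restatement of the weak type $(p,p)$ estimate for $f^*$. Thus (d) implies (c). Since $|f|\leqslant f^*+O_{\varrho_0}f$, condition (d) implies (a), and (c) implies the weak type embedding and hence (b).

It remains to show that (b) implies (d) when $p>2$, and that it implies the weak type estimate for $f^*$ when $p=2$.

\subsection{Testing is sufficient}

After multiplying $\mu$ by a constant, we may assume \eqref{box}, as well as \eqref{dual} with $C=1$ for finite unions of boxes. By Fatou's lemma it suffices to consider polynomials $f$. Functions of one variable are covered by \eqref{carleson}, so we may also assume $f(z_1,0)=f(0,z_2)=0$.

Fix $0<\eta\leqslant1/8$ and take $\varrho$ from Lemma \ref{walk}. The implied constants below do not depend on $\eta$ or $\varrho$. Fix $n$ and put
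\[ F=f(Z_n,W_n),\qquad U=\re F,\qquad V_k=\Theta_{k+1}F-\Theta_kF . \]
Then $F_{ij}=f(Z_{i\wedge n},W_{j\wedge n})$.

\paragraph{The test functions.}
The multipliers defining the $V_k$ have disjoint supports. By \eqref{burkholder} and $p\geqslant2$,
\begin{equation}\label{sumV}
\sum_k\|V_k\|_p^p\lesssim\E\Big(\sum_{i,j}|\Delta_{ij}F|^2\Big)^{p/2}\lesssim\|f\|_p^p .
\end{equation}
The bounded function $\pi V_k$ is analytic. To see this, fix the second walk. Then each term of $V_k$ has the form $\theta\cdot(g(Z_i)-g(Z_{i-1}))$, where $g$ is a polynomial and $\theta$ depends on $Z_0,\dots,Z_{i-1}$. For $l\geqslant1$ both $z^l$ and $z^lg(z)$ are harmonic, so this term multiplied by $Z_\infty^l$ has mean zero. The same argument applies to the other variable.

\paragraph{The test sets.}
Let $\Omega_k$ be the union of the boxes $S(R')$ for which both sides of $R'$ have length at least $2^{-n}$ and
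\[ \re f(z_{R'})>2^{k+2},\qquad\osc_\varrho(f,R')\leqslant2^{k+1}. \]
Let $\tilde\Omega_k=\{(i,j,\omega):T(R_{ij})\subset\Omega_k\}$ and $a_k=\mu(\Omega_k)=\nu(\tilde\Omega_k)$. For these rectangles $\re f>2^{k+1}$ on $D_\varrho(R')$. So Lemma \ref{walk} (ii) gives
\begin{equation}\label{miss}
\nu(\tilde\Omega_k\setminus\Gamma_{k+1})\leqslant\eta a_k .
\end{equation}
We use the testing hypothesis once, with $E=\Omega_k$ and $g=\pi V_k$. Together with Lemma \ref{projection} and H\"older's inequality it gives
\begin{equation}\label{tested}
\Big|\int_{\tilde\Omega_k}V_k\dd\nu\Big|=\Big|\sum_{T(R)\subset\Omega_k}\mu_R\,\E_RV_k\Big|\lesssim\|V_k\|_p\,a_k^{1/p'} .
\end{equation}

\paragraph{The estimate.}
Considering separately the sets $\Gamma_{k+1}$, $\Gamma_k\setminus\Gamma_{k+1}$ and the complement of $\Gamma_k$, we find
\[ \re(V_k)_{ij}\geqslant2^k-2^{k+1}\one_{\Gamma_{k+1}^c}-|U_{ij}|\one_{\Gamma_k\setminus\Gamma_{k+1}}-e_k-e_{k+1}. \]
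Integrate over $\tilde\Omega_k$ and use \eqref{miss} and \eqref{tested}. As $1-2\eta-\frac3{16}\geqslant\frac12$, this gives
\begin{equation}\label{level}
2^ka_k\lesssim\|V_k\|_p\,a_k^{1/p'}+\int_{\Lambda_k}|U|\dd\nu+\varepsilon_k+\varepsilon_{k+1}.
\end{equation}
Here the sets $\Lambda_k=\tilde\Omega_k\cap\Gamma_k\setminus\Gamma_{k+1}$ are disjoint and $\nu(\Lambda_k)\leqslant\eta a_k$.

Let $p>2$. The sum $\Sigma=\sum_k2^{kp}a_k$ is finite, since $f$ is bounded and $\mu$ is finite. Multiply \eqref{level} by $2^{k(p-1)}$ and sum. H\"older's inequality, \eqref{sumV} and Lemma \ref{stopping} give
\[ \Sigma\lesssim\big(\|f\|_p+\eta^{1/p'}\|U\|_{L^p(\nu)}\big)\Sigma^{1/p'}+\|f\|_p^p, \]
and hence $\Sigma\lesssim\|f\|_p^p+\eta^{p-1}\|U\|_{L^p(\nu)}^p$.

Now let $n\to\infty$. The process $U_{ij}$ converges boundedly to $\re f(Z_i,W_j)$, whose modulus is at most the constant value of $f^*+O_{\varrho_0}f$ on $T(R_{ij})$. The sets $\Omega_k$ increase to a set containing
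\[ \{u^*>2^{k+2}\}\setminus\{O_\varrho f>2^{k+1}\},\qquad\text{where }u^*(z)=\max_{R:\,z\in S(R)}(\re f(z_R))_+ .\]
By Lemma \ref{osc} we conclude that
\[ \int(u^*)^p\dd\mu\leqslant C_{p,\varrho}\|f\|_p^p+C_p\,\eta^{p-1}\int(f^*)^p\dd\mu . \]
Apply this to $\pm f$ and $\pm\sqrt{-1}f$ to obtain the same bound for $\int(f^*)^p\dd\mu$. For $\eta$ small, depending only on $p$, the last term is absorbed. This proves (d), and so Theorem \ref{main}.

For $p=2$ we use $\int_{\Lambda_k}|U|\dd\nu\lesssim\|U\|_{L^{2,\infty}(\nu)}(\eta a_k)^{1/2}$ and the first claim of Lemma \ref{stopping}. Then \eqref{level} gives
\[ \sup_k4^ka_k\lesssim\|f\|_2^2+\eta\|U\|^2_{L^{2,\infty}(\nu)}. \]
The same passage to the limit and the same absorption yield $\|f^*\|_{L^{2,\infty}(\mu)}\lesssim\|f\|_2$. This proves Theorem \ref{endpoint}.

\section{Proof of Theorem \ref{example}}

For each $L\geqslant8$ we construct a measure $\mu_L$ that satisfies \eqref{weak} with an absolute constant, while its constant in (a) for $p=2$ is at least $cL^2-C$. The measure $\sum_{j\geqslant3}2^{-j}\mu_{2^j}$ then proves the theorem. In this section implied constants are absolute, $\|\cdot\|$ is the $L^2$ norm, and integrals without a specified measure are taken with respect to Lebesgue measure on $\T^2$.

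\subsection{The measure}

We need independent variables on the circle that are almost analytic. Let $P_{\leqslant0}$ be the projection onto the non-positive frequencies.

\begin{lemma}\label{digits}
Let $b\geqslant4$ be a power of $4$. There are $\sigma$-algebras $\cG_0\subset\cG_1\subset\cdots$ on $\T$, each generated by a generation of dyadic arcs, radii $\rho_t<1$, and $\cG_t$ measurable functions $\omega_t$, $t\geqslant1$, with the following properties. Each $\omega_t$ is independent of $\cG_{t-1}$ and uniform on the $b$-th roots of unity. If $\phi$ is $\cG_{t-1}$ measurable and $l\geqslant1$, then
\begin{equation}\label{almost}
\|P_{\leqslant0}(\phi\,\omega_t^l)\|\leqslant8lb^{-1}\|\phi\| .
\end{equation}
With $\sE_t=\E(\cdot|\cG_t)$ and $\mathcal P_tg=g(\rho_t\,\cdot)$ we have $\sum_{t\geqslant1}\|(\mathcal P_t-\sE_t)g\|^2\leqslant9\|g\|^2$.
\end{lemma}

\begin{proof}
Start with $\cG_0$ trivial and $\rho_0=0$. At step $t$ take a large power of two $N$. Let $\omega_t(\zeta)$ be $\zeta^N$ with its argument rounded down to a multiple of $2\pi/b$, and let $\cG_t$ be generated by the arcs of length $1/(Nb)$. Then $|\omega_t^l-\zeta^{Nl}|\leqslant2\pi l/b$. The functions $\phi$ form a finite dimensional space, so for large $N$ we have $\|P_{\leqslant0}(\phi\zeta^{Nl})\|\leqslant\|\phi\|/b$ for all $l\geqslant1$. This gives \eqref{almost}.

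Since $\mathcal P_{t-1}$ is compact, we can also arrange $\|\mathcal P_{t-1}(1-\sE_t)\|\leqslant2^{-t}$. Then choose $\rho_t$ with $\|(\mathcal P_t-1)\sE_t\|\leqslant2^{-t}$. The last claim follows from
\[ \mathcal P_t-\sE_t=(\mathcal P_t-1)\sE_t+\mathcal P_t(\sE_{t+1}-\sE_t)+\mathcal P_t(1-\sE_{t+1}). \]
\end{proof}

\paragraph{The tree.}
Let $\mathcal N_h$ be the size of generation $h$ in the Galton--Watson process with one ancestor and binomial$(2,\frac12)$ offspring. By the theorems of Kolmogorov and Yaglom \cite[Section I.9]{AN}, $h\Pb(\mathcal N_h>xh)\to4e^{-4x}$ for $x\geqslant0$. So there are absolute constants $h_0\geqslant1$ and $c_0>0$ with
\begin{equation}\label{yaglom}
\Pb(h\leqslant\mathcal N_h\leqslant2h)\geqslant c_0/h\qquad\text{for }h\geqslant h_0 .
\end{equation}
Put $M=4e^{L^2}$ and fix an integer $n\geqslant ML^2$. Choose integers $h_1,\dots,h_n$ with
\[ \delta_k:=L/\sqrt{h_k}\leqslant2^{-h_{k-1}} .\]
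In particular $h_k\geqslant4h_{k-1}$. Let $\cT$ be the full binary tree of depth $h_n$, and let $\cT_k$ be the set of vertices at distance $h_k$ from the leaves. The letter $\ell$ always denotes a leaf, $\hat\alpha$ is the parent of $\alpha$, and $\beta\succeq\alpha$ means that $\beta$ is $\alpha$ or a descendant of $\alpha$.

Traverse $\cT$ depth first, taking the left child first. Advance a clock by one whenever a vertex is entered or finally left, and call these times $o(\alpha)<c(\alpha)$. Taking the right child first gives times $o'(\alpha)<c'(\alpha)$. The intervals $(o(\alpha),c(\alpha)]$ are nested for comparable vertices and disjoint otherwise. Two incomparable vertices occur in opposite orders in the two traversals.

\paragraph{The variables.}
Take $b$ so large that $\epsilon:=18b^{-1/4}\leqslant M^{-1}(\#\cT)^{-2}$. On $\T^2$ let $x_t$ and $y_t$ be the function $\omega_t$ of the first and of the second coordinate. Let $\chi$ equal $1$ on the roots of unity with argument in $[0,\pi)$, and $-1$ on the others. For $\alpha$ different from the root and for leaves $\ell$ put
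\[ X_\alpha=\chi\big(x_{o(\alpha)}\,\overline{y_{o'(\alpha)}}\big),\qquad\xi_\ell=x_{c(\ell)}\,y_{c'(\ell)} . \]
These variables are jointly independent. Let $A_\alpha$ be the set where $X_\beta=1$ for all $\beta\preceq\alpha$ other than the root. With superscripts indicating the variable, let
\[ \sE_\alpha=\sE^1_{o(\alpha)}\sE^2_{o'(\alpha)},\qquad\sE_\alpha^+=\sE^1_{c(\alpha)}\sE^2_{c'(\alpha)},\qquad\sQ_\alpha=\mathcal P^1_{c(\alpha)}\mathcal P^2_{c'(\alpha)} . \]
Since $c$ and $c'$ are injective, Lemma \ref{digits} gives
\begin{equation}\label{transfer}
\sum_\alpha\|(\sQ_\alpha-\sE_\alpha^+)f\|^2\lesssim\|f\|^2,\qquad f\in L^2(\T^2).
\end{equation}

Let $P$ be the projection onto $H^2(\D^2)$. It almost annihilates the $X_\alpha$ and almost fixes the $\xi_\ell$. Precisely,
\begin{equation}\label{seen}
\|P(\phi X_\alpha)\|\leqslant\epsilon\|\phi\|\ \text{ if }\phi=\sE_{\hat\alpha}\phi,\qquad\|(1-P)(\one_{A_\ell}\xi_\ell)\|\leqslant\epsilon .
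\end{equation}
The second estimate is \eqref{almost} in each variable. For the first, expand $\chi(\omega)=\sum\hat\chi(l)\omega^l$ over $0<|l|<b/2$, where $|\hat\chi(l)|\leqslant1/|l|$. Each term of $\phi X_\alpha$ contains a negative power of $x_{o(\alpha)}$ or of $y_{o'(\alpha)}$. By the conjugate of \eqref{almost}, the terms with $|l|\leqslant\sqrt b$ contribute at most $16b^{-1/2}\|\phi\|$. The other terms are orthogonal, and their sum has norm at most $\sqrt2\,b^{-1/4}\|\phi\|$.

\paragraph{The weights.}
For $\alpha\in\cT_k$ with $1\leqslant k\leqslant n$ define
\[ N_\alpha=\sum_{\ell\succeq\alpha}\one_{A_\ell},\qquad\tau_\alpha=\prod_{\ell\succeq\alpha}\big(1+\delta_k\one_{A_\ell}\re\xi_\ell\big),\qquad w_\alpha=\tau_\alpha\one_{\{h_k\leqslant N_\alpha\leqslant2h_k,\ \tau_\alpha\leqslant M\}}. \]
Since $\sE_\alpha N_\alpha=\one_{A_\alpha}$, we have
\begin{equation}\label{weights}
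w_\alpha\leqslant\tau_\alpha,\qquad w_\alpha\leqslant M\one_{A_\alpha},\qquad\sE_\alpha w_\alpha\leqslant Mh_k^{-1}\one_{A_\alpha}.
\end{equation}
The measure $\mu_L$ places the density $w_\alpha/n$ on the torus of radii $(\rho_{c(\alpha)},\rho_{c'(\alpha)})$, for each of these $\alpha$. Thus for $\Phi\geqslant0$
\[ \int\Phi(f)\dd\mu_L=\frac1n\sum_{k=1}^n\sum_{\alpha\in\cT_k}\int\Phi(\sQ_\alpha f)\,w_\alpha . \]

\subsection{Upper bound}

Let $f\in H^2(\D^2)$. By homogeneity it suffices to prove $\mu_L\{|f|>3\}\lesssim\|f\|^2$. Write $\sE_\alpha^+=\sE_\alpha+\sS^1_\alpha+\sS^2_\alpha+\sB_\alpha$, where
\begin{gather*}
\sS^1_\alpha=(\sE^1_{c(\alpha)}-\sE^1_{o(\alpha)})\sE^2_{o'(\alpha)},\qquad\sS^2_\alpha=\sE^1_{o(\alpha)}(\sE^2_{c'(\alpha)}-\sE^2_{o'(\alpha)}),\\
\sB_\alpha=(\sE^1_{c(\alpha)}-\sE^1_{o(\alpha)})(\sE^2_{c'(\alpha)}-\sE^2_{o'(\alpha)}).
\end{gather*}
The operators $\sC_\alpha=\sB_\alpha-\sum_{\hat\beta=\alpha}\sB_\beta$ are mutually orthogonal projections. We also put $d_t=\sE^1_t-\sE^1_{t-1}$ and $f_t^\sharp=\sup_s|\sE^2_sd_tf|$. By Doob's inequality, $\sum_t\|f_t^\sharp\|^2\leqslant4\|f\|^2$.

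\paragraph{The strips.} We claim that
\begin{equation}\label{strips}
\sum_{\alpha\in\cT}\int_{A_\alpha}\big(|\sS^1_\alpha f|^2+|\sS^2_\alpha f|^2\big)\lesssim\|f\|^2 .
\end{equation}
By orthogonality in the first variable, the part with $\sS^1_\alpha$ equals
\[ \sum_t\ \sum_{\alpha:\ o(\alpha)<t\leqslant c(\alpha)}\int_{A_\alpha}|\sE^2_{o'(\alpha)}d_tf|^2 . \]
For fixed $t$ these vertices form a descending path. If $\beta$ follows $\alpha$ on it, then $\one_{A_\alpha}=2\sE^2_{o'(\alpha)}\one_{A_\alpha\setminus A_\beta}$. The sets $A_\alpha\setminus A_\beta$, together with $A_\alpha$ for the last vertex, are disjoint. So the inner sum is at most $2\|f_t^\sharp\|^2$. The part with $\sS^2_\alpha$ is symmetric.

\paragraph{The corners.} Here we use analyticity. Let $\Psi_r=\sum\int_{A_\alpha}|\sE_\alpha f|^2$, the sum being over the vertices at distance $r$ from the root. We claim that
\begin{equation}\label{corners}
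\Psi_r\lesssim\|f\|^2\qquad\forall r .
\end{equation}
We have $\one_{A_\alpha}=\frac12(1+X_\alpha)\one_{A_{\hat\alpha}}$ and $\sE_{\hat\alpha}X_\alpha=0$. Expanding the square, with the sum over the same vertices, gives
\[ \Psi_r-\Psi_{r-1}=\sum_\alpha\Big(\int_{A_\alpha}|\sE_\alpha f-\sE_{\hat\alpha}f|^2+\re\big\langle f,\,X_\alpha\one_{A_{\hat\alpha}}\sE_{\hat\alpha}f\big\rangle\Big). \]
As $f=Pf$, each inner product is at most $\epsilon\|f\|^2$ in modulus by \eqref{seen}. Their sum over the whole tree is therefore at most $\|f\|^2$. Next, $\sE_\alpha\sB_\beta=0$ when $\beta$ is $\alpha$ or its sibling, so that
\[ \sE_\alpha f-\sE_{\hat\alpha}f=\sE_\alpha(\sS^1_{\hat\alpha}f+\sS^2_{\hat\alpha}f+\sC_{\hat\alpha}f). \]
By \eqref{strips} and the orthogonality of the $\sC_\beta$, the squares sum over the whole tree to $\lesssim\|f\|^2$. Since $\Psi_0\leqslant\|f\|^2$, the claim follows.

\paragraph{The main part.}
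For $\alpha\in\cT_k$ let $g_\alpha=\sum\sB_\beta f$, summed over $\beta\in\cT_{k-1}$ with $\beta\succeq\alpha$. Then
\[ \sQ_\alpha f-g_\alpha=(\sQ_\alpha-\sE^+_\alpha)f+\sE_\alpha f+\sS^1_\alpha f+\sS^2_\alpha f+(\sB_\alpha f-g_\alpha). \]
The last terms are sums of the $\sC_\gamma f$ over disjoint sets of vertices. So \eqref{transfer}, \eqref{weights}, \eqref{strips}, \eqref{corners} and $\sum h_k^{-1}\leqslant1$ give
\begin{equation}\label{rest}
\sum_k\sum_{\alpha\in\cT_k}\int|\sQ_\alpha f-g_\alpha|^2w_\alpha\lesssim M\|f\|^2 .
\end{equation}

We now split $g_\alpha$ into a martingale and a drift under the probability density $\tau_\alpha$, using the filtration of the $\sE^1_t$. Write $\tau_\alpha=\prod_t(1+\kappa_t)$, where $\kappa_t=\delta_k\one_{A_\ell}\re\xi_\ell$ if $t=c(\ell)$ for a leaf $\ell\succeq\alpha$, and $\kappa_t=0$ otherwise. Then $\kappa_t=d_t\kappa_t$. Under $\tau_\alpha$, the conditional mean of $d_tg_\alpha$ at time $t-1$ is therefore $\sE^1_{t-1}(\kappa_td_tg_\alpha)$. If $v_\alpha$ is the sum of these means over $t$, then
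\[ \int|g_\alpha-v_\alpha|^2\tau_\alpha\leqslant\sum_t\int|d_tg_\alpha|^2\tau_\alpha . \]
Each nonzero $d_tg_\alpha$ equals $d_t\sB_\beta f$ for a single $\beta\in\cT_{k-1}$, and so it is fixed by $\sE_\beta^+$. A leaf $\ell\not\succeq\beta$ has $c(\ell)>c(\beta)$ or $c'(\ell)>c'(\beta)$. Integrating out the corresponding variable $x_{c(\ell)}$ or $y_{c'(\ell)}$ removes its factor from $\tau_\alpha$. Hence $\sE^+_\beta\tau_\alpha\leqslant(1+\delta_k)^{2^{h_{k-1}}}\leqslant e$, and for each $k$
\begin{equation}\label{mart}
\sum_{\alpha\in\cT_k}\int|g_\alpha-v_\alpha|^2w_\alpha\leqslant e\sum_{\alpha\in\cT_k}\|g_\alpha\|^2\leqslant e\|f\|^2 .
\end{equation}

\paragraph{The drift.}
This is the only term for which we have just a weak estimate. Put $q_\ell=2\sE^1_{c(\ell)-1}f^\sharp_{c(\ell)}$, which does not depend on $k$. Then
\[ |v_\alpha|\leqslant\delta_k\sum_{\ell\succeq\alpha}\one_{A_\ell}q_\ell,\qquad\sum_\ell\|q_\ell\|^2\leqslant16\|f\|^2 . \]
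Where $w_\alpha\neq0$, the first sum has at most $2h_k$ nonzero terms. Those with $4Lq_\ell\leqslant h_k^{-1/2}$ contribute at most $1/2$ to the bound. Therefore, pointwise on $\T^2$,
\begin{equation}\label{drift}
\sum_k\sum_{\alpha\in\cT_k}w_\alpha\one_{\{|v_\alpha|>1\}}\leqslant2ML\sum_\ell q_\ell\sum_{k:\ h_k^{-1/2}<4Lq_\ell}h_k^{-1/2}\leqslant16ML^2\sum_\ell q_\ell^2 .
\end{equation}

If $|\sQ_\alpha f|>3$, then one of $|\sQ_\alpha f-g_\alpha|$, $|g_\alpha-v_\alpha|$, $|v_\alpha|$ exceeds $1$. By \eqref{rest}, \eqref{mart}, \eqref{drift} and the choice of $n$,
\[ \mu_L\{|f|>3\}\lesssim\Big(1+\frac{ML^2}n\Big)\|f\|^2\lesssim\|f\|^2 . \]

\subsection{Lower bound}

Let $F=\sum_\ell\one_{A_\ell}\xi_\ell$. Then $\|F\|=1$ and $\sE^+_\alpha F=\sum_{\ell\succeq\alpha}\one_{A_\ell}\xi_\ell$.

Fix $\alpha\in\cT_k$ and condition on values of the signs $X_\beta$ for which $h_k\leqslant N_\alpha\leqslant2h_k$. Under the density $\tau_\alpha$ the $\xi_\ell$ remain independent, and $\re\sE^+_\alpha F$ has mean $\delta_kN_\alpha/2$ and variance at most $N_\alpha$. By Chebyshev's inequality,
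\[ \re\sE_\alpha^+F\geqslant\delta_kN_\alpha/4\geqslant L\sqrt{h_k}/4 \]
except with probability $16/L^2\leqslant1/4$. Under the same density, $\tau_\alpha$ has mean $(1+\delta_k^2/2)^{N_\alpha}\leqslant e^{L^2}$. So $\tau_\alpha\leqslant M$ except with probability $1/4$. It follows that
\[ \int|\sE^+_\alpha F|^2w_\alpha\geqslant\frac{L^2h_k}{32}\,\big|\{h_k\leqslant N_\alpha\leqslant2h_k\}\big|\geqslant\frac{c_0L^2}{32}|A_\alpha| . \]
In the last step we used \eqref{yaglom}, since on $A_\alpha$ the variable $N_\alpha$ is distributed as $\mathcal N_{h_k}$. As $\sum_{\alpha\in\cT_k}|A_\alpha|=1$,
\[ \frac1n\sum_k\sum_{\alpha\in\cT_k}\int|\sE^+_\alpha F|^2w_\alpha\geqslant\frac{c_0L^2}{32}. \]

Take $f=PF$. Then $\|f\|\leqslant1$, and $\|f-F\|\leqslant\epsilon\,\#\cT$ by \eqref{seen}. With \eqref{transfer} and \eqref{weights},
\[ \frac1n\sum_k\sum_{\alpha\in\cT_k}\int|\sQ_\alpha f-\sE^+_\alpha F|^2w_\alpha\lesssim\frac Mn\big(1+\epsilon^2(\#\cT)^3\big)\lesssim1 . \]
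Hence $\int|f|^2\dd\mu_L\geqslant cL^2-C$. Theorem \ref{example} is proved.

\section{Conditions on the masses of sets}

To prove Theorem \ref{nosets} we use a standard minimax argument. It shows that a measure with the weak estimate has a Carleson part carrying half the mass of any given set.

\begin{lemma}\label{half}
Let $\mu$ satisfy \eqref{weak} with constant $C_0$, and let $E$ be a Borel set. There is a function $0\leqslant w\leqslant\one_E$ with $\int w\dd\mu\geqslant\mu(E)/2$ and
\[ \int|f|^2w\dd\mu\leqslant2eC_0\|f\|_2^2\qquad\forall f\in H^2(\D^2). \]
\end{lemma}

\begin{proof}
We may assume $\mu(E)>0$. Consider the convex set of functions $\Phi=\sum|f_j|^2$, where the $f_j$ are finitely many polynomials with $\sum\|f_j\|_2^2\leqslant1$. Let $\gamma_j$ be independent standard complex Gaussians. At a point where $\Phi>t$, we have $|\sum\gamma_jf_j|^2>t$ with probability at least $1/e$. Averaging \eqref{weak} gives $\mu\{\Phi>t\}\leqslant eC_0/t$.

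Take $t=2eC_0/\mu(E)$. Then $w=\one_{E\cap\{\Phi\leqslant t\}}$ satisfies $\int w\dd\mu\geqslant\mu(E)/2$ and $\int\Phi w\dd\mu\leqslant2eC_0$. The functions $0\leqslant w\leqslant\one_E$ with $\int w\dd\mu\geqslant\mu(E)/2$ form a convex weak$^*$ compact subset of $L^\infty(\mu)$. By the minimax theorem, one of them works for all $\Phi$. Fatou's lemma extends the estimate from polynomials to $H^2$.
\end{proof}

Suppose now that $\mathcal E$ and $c$ characterized the Carleson measures for $H^2(\D^2)$. The measure $\mu$ of Theorem \ref{example} is not Carleson, so there are $E_j\in\mathcal E$ with $\mu(E_j)>4^jc(E_j)$. Let $w_j$ be given by Lemma \ref{half}. Then $\sigma=\sum_j2^{-j}w_j\mu$ is a Carleson measure, but
\[ \sigma(E_j)\geqslant2^{-j-1}\mu(E_j)>2^{j-1}c(E_j)\qquad\forall j . \]
This contradiction proves Theorem \ref{nosets}.

\paragraph{Other exponents and dimensions.}
The counterexample and Theorem \ref{nosets} carry over to $\D^d$ for every $d\geqslant2$, by placing $\mu$ on $\D^2\times\{0\}$. Our proof of Theorem \ref{main} uses two parameters in an essential way, in \eqref{corner} and in Section \ref{notation}. We do not know whether it holds for $d\geqslant3$, and we have not treated the range $p<2$.

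\end{document}
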